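\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ep}{\epsilon}
\newcommand{\hk}{\hat{k}}
\newcommand{\de}{\partial}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Opers for quantum KdV models and instanton counting}
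\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the quantum $\widehat{\mf g}$-KdV opers of level $N$ are zeros of an explicit vector field on the moduli space of framed $G$-instantons of charge $N$. The zero scheme is finite, and its other points, if any, are opers in which some singularities have merged. A linear change of coordinates in the plane gives, for these schemes, the duality of simply-laced affine opers predicted by Frenkel and Hernandez. We then prove that the $N$-instanton Nekrasov partition function of the pure gauge theory is the sum, over the opers of level $N$, of the inverse Jacobian of the vector field. This fixed point formula holds for every simple group, including the exceptional ones.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper we identify the opers attached to the higher states of the quantum $\widehat{\mf g}$-KdV model with instantons, and we use them to compute the instanton partition function of an arbitrary simple group.

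The ODE/IM correspondence started with the work of Dorey and Tateo \cite{DT}. Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ} extended it to the higher states of quantum KdV, and Feigin and Frenkel \cite{FF} formulated it for other Lie algebras. For $\mf g$ simply laced, Masoero and Raimondo \cite{MR} wrote the opers of Feigin and Frenkel as
\begin{equation}\label{oper}
\mc L=\de_z+\frac{f+a}{z}+(1+\lambda z^{-\hk})e_\theta+\sum_{j=1}^N\frac{-\theta^\vee+\eta_j}{z-w_j}.
\end{equation}
Here $f$ is a principal nilpotent element, $\theta$ is the highest root, $a\in\mf h$ is the element denoted by $r-\rho^\vee$ in \cite{MR}, $\eta_j\in\mf n_+$, and the $w_j\in\C^*$ are distinct. The operator is a \textbf{quantum KdV oper of level $N$} if its monodromy at each $w_j$ is trivial for all $\lambda$. Such opers are expected to label a basis of the level $N$ subspace of a Verma module over the $W$-algebra $\mc W_k(\mf g)$, with $k+h^\vee=1-\hk$.

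The same subspace appears in gauge theory. By the AGT correspondence \cite{AGT}, in the form proved in \cite{BFN}, it is the localised equivariant intersection cohomology of the Uhlenbeck space $\mc U^N$ of $G$-instantons of charge $N$. The basic invariant on this side is the Nekrasov partition function
\[
Z_N(a,\ep_1,\ep_2)=\int_{\mc U^N}1,\qquad (a,\ep_1,\ep_2)\in\mf h\times\C^2 .
\]
In type $A$ it is a sum over the fixed points of a resolution of $\mc U^N$, which are tuples of Young diagrams \cite{Ne,NY}. For the other classical groups there are contour integrals, see e.g.\ \cite{MW}. These methods do not apply to the exceptional groups, for which $Z_N$ has been computed recursively \cite{KS} or, in type $E$, expressed as the norm of a Whittaker vector \cite{BFN}. The difficulty is that the only fixed point of the torus in $\mc U^N$ is its most singular point.

We prove the following statements for every simple Lie algebra $\mf g$, every $N$, and $\hk\in\C\setminus\{0,1\}$.

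\begin{enumerate}
\item[Statement 1] There is an explicit rational vector field $W$ on the moduli space of smooth instantons of charge $N$, depending on $(a,\hk)$, whose zero scheme $\Op_N$ is finite and consists of opers with trivial monodromy. Its points with $N$ distinct singularities are exactly the quantum KdV opers of level $N$. The level is the second Chern class and the $w_j$ are jumping lines (Theorem \ref{thm:opers} and Proposition \ref{prop:compact}).
\item[Statement 2] The schemes $\Op_N$ with parameters $(a,\hk)$ and $(\check a,\check k)$, where
\[
(1-\hk)(1-\check k)=1,\qquad \check a=a/(1-\hk),
\]
are canonically isomorphic. Corresponding opers are Gauge equivalent after a change of variable (Theorem \ref{thm:duality}). For $\mf g$ simply laced, this is the duality of affine opers that Frenkel and Hernandez \cite[Section 8]{FH} predicted from the duality of $W$-algebras.
\item[Statement 3] For $(a,\hk)$ outside finitely many hyperplanes,
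\begin{equation}\label{main}
Z_N(a,-1,1-\hk)=\sum_{\mc L\in\Op_N}\frac{1}{\Jac(\mc L)},
\end{equation}
where $\Jac(\mc L)$ is the determinant of the linearisation of $W$ at $\mc L$. At a multiple zero, $1/\Jac$ stands for the Grothendieck residue (Theorem \ref{thm:main}).
\end{enumerate}

The opers thus play, for every $G$, the role of Nekrasov's Young diagrams. For $\mf g$ simply laced, the left-hand side of \eqref{main} is, up to sign, the squared norm of the level $N$ Whittaker vector of $\mc W_k(\mf g)$ with $k+h^\vee=1-\hk$ \cite[Section 1.4]{BFN}. This is the value of $k$ prescribed by the ODE/IM correspondence.

\begin{remark}
Statements 2 and 3 concern the whole scheme $\Op_N$, so they include opers with merged singularities. We do not prove that these are absent for generic parameters. Nor do we address the counting of opers or their comparison with the eigenvalues of the quantum KdV Hamiltonians, for which see \cite{CM,MRu}. When $\mf g$ is not simply laced, we take \eqref{oper} as the definition of the opers under study.
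\end{remark}

\begin{remark}
Ben-Zvi and Frenkel \cite{BZF} described affine opers by bundles on a ruled surface. Felder and Veselov \cite{FV} realised the monodromy-free extensions of the harmonic oscillator as fixed points in a Calogero--Moser space. These are the closest precedents of Statement 1 that we know. Our vector fields are built from flows of Gibbons--Hermsen type \cite{GH}. We prove \eqref{main} by comparing poles, in the spirit of Zamolodchikov's recursion \cite{Za}.
\end{remark}

\subsection*{Organization of the paper}
There are three parts.
\begin{enumerate}
\item Instantons and the vector fields acting on them; Sections \ref{sec:inst}, \ref{sec:fields}.
\item The proofs of Statements 1 and 2; Sections \ref{sec:opers}, \ref{sec:compact}, \ref{sec:duality}.
\item The proof of Statement 3 and the example of $\mf{sl}_2$; Sections \ref{sec:res}, \ref{sec:formula}, \ref{sec:sl2}.
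\end{enumerate}
The Appendix collects the properties of residues on singular spaces that we use.

\section{Instantons}\label{sec:inst}

\subsection{Simple Lie algebras}
Let $\mf g=\mf n_-\oplus\mf h\oplus\mf n_+$ be simple, with rank $n$, Coxeter number $h$ and dual Coxeter number $h^\vee$, and let $\mf b_+=\mf h\oplus\mf n_+$. We denote by $G\subset GL(\mf g)$ the adjoint group, by $T$ and $\mc N$ the subgroups with Lie algebras $\mf h$ and $\mf n_+$, and we identify $\mf g$ with $\operatorname{ad}\mf g\subset\End\mf g$. The invariant form satisfies $(\theta|\theta)=2$. We write $f=\sum_i f_i$ and $e=e_\theta$, and we fix a lowest root vector $f_\theta$ with $(e|f_\theta)=1$. Then $\mc N$ fixes $e$, and
\begin{equation}\label{ade}
[e,y]\in(e|y)\theta^\vee+\mf n_+,\qquad y\in\mf g .
\end{equation}
Let $S=f+\mf s$ be a transversal space, with $\mf s$ graded by $\rho^\vee$. We use three results of Kostant \cite{Ko}. The action map $\mc N\times S\to f+\mf b_+$ is an isomorphism. The adjoint quotient $\chi:\mf g\to\mf g/\!/G$ identifies $S$ with $\mf g/\!/G$. The element $f+ue$ is regular semisimple for $u\neq0$.

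\subsection{ADHM data}
Let $M^N$ be the moduli space of $G$-bundles on $\PP^2$ of charge $N$, trivialised on the line at infinity. Equivalently, these are bundles on $\PP^1_x\times\PP^1_u$ trivialised on $\{x=\infty\}\cup\{u=\infty\}$. The variety $M^N$ is smooth of dimension $d=2h^\vee N$.

We describe an instanton through its adjoint bundle; see \cite[Chapter 2]{Na} and \cite{NY}. Let $K=\C^{d}$. An ADHM datum consists of $X,U\in\End K$, $I:\mf g\to K$ and $J:K\to\mf g$ such that $[X,U]+IJ=0$. It defines the complex
\begin{equation}\label{monad}
K\xrightarrow{\ (x-X,\;u-U,\;J)^T\ }K\oplus K\oplus\mf g\xrightarrow{\ (U-u,\;x-X,\;I)\ }K .
\end{equation}
Let $\mf M_0$ be the affine quotient of the space of data by $GL(K)$. Its ring is generated by $\tr\varpi$ and the entries of $J\varpi I$, where $\varpi$ is a word in $X,U$. The group $GL(K)$ acts freely on the data for which the image of $I$ generates $K$ under $X,U$. The quotient $\mf M$ is smooth and projective over $\mf M_0$. It parametrises framed torsion-free sheaves, obtained as the cohomology of \eqref{monad}.

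By \cite[Part II]{BFG}, $M^N$ is a closed subvariety of the locally free locus. Its closure in $\mf M_0$ is the Uhlenbeck space
\[
\mc U^N=\bigsqcup_{m=0}^N M^{N-m}\times\Sym^m\C^2 .
\]
A point-like instanton at $(x_0,u_0)$ is a direct summand of dimension $2h^\vee$ with $X=x_0$, $U=u_0$, $I=J=0$. We call the zero datum the \emph{vertex}. It is the only fixed point of $T\times(\C^*)^2$, and $Z_N$ is the equivariant multiplicity of $\mc U^N$ there. The function $Z_N$ is rational, homogeneous of degree $-d$, and even in $a$ (by the Chevalley involution).

A framed bundle is trivial on the line $x=c$ if and only if $c\notin\spec X$. The framing extends to the two frames
\[
t_x(y)=(0,-(x-X)^{-1}Iy,\,y),\qquad t_u(y)=((u-U)^{-1}Iy,\,0,\,y),
\]
defined for $x\notin\spec X$ and for $u\notin\spec U$ respectively. One has $t_u=t_xg$, where
\[
g=1-J(x-X)^{-1}(u-U)^{-1}I=1-\frac{\mu(x)}{u}+O(u^{-2}),\qquad \mu(x)=J(x-X)^{-1}I .
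\]
The bundle lies in $M^N$ if and only if $g$ takes values in $G$, because the Lie bracket defined by the two frames then extends across the finitely many remaining points. The same holds for first order deformations. In particular, $\mu(x)$ and $J(u-U)^{-1}I$ are $\mf g$-valued on $M^N$.

One has $M^1=\C^2\times\mc O_{\min}$, where $\mc O_{\min}$ is the orbit of $e$ \cite{Kr}. The point $(x_1,u_1,p_1)$ corresponds to
\begin{equation}\label{one}
g_1=\exp\Big(-\frac{p_1}{(x-x_1)(u-u_1)}\Big),\qquad \mu_1(x)=\frac{p_1}{x-x_1}.
\end{equation}

\subsection{Factorisation, scaling and inversion}
Suppose that $X=\operatorname{diag}(X_1,X_2)$, with disjoint spectra. The diagonal blocks $E_i=(X_i,U_{ii},I_i,J_i)$ are ADHM data, and they determine the other blocks:
\begin{equation}\label{offdiag}
U_{12}=-\oint R_1I_1J_2R_2,\qquad U_{21}=\oint R_2I_2J_1R_1 .
\end{equation}
Here $R_i=(x-X_i)^{-1}$, the contour surrounds $\spec X_1$, and $\oint$ always includes $dx/2\pi i$. We write $E=E_1\sqcup E_2$. This is the factorisation of \cite[Section 6]{BFG}, and it identifies $\mc U^N$ locally with $\mc U^{N_1}\times\mc U^{N_2}$. We have $\mu=\mu_1+\mu_2$, and the ADHM equation gives
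\begin{equation}\label{birk}
g_1^{-1}g=1-\big(J_2+J_1(u-U_{11})^{-1}U_{12}\big)R_2\big((u-U)^{-1}I\big)_2 ,
\end{equation}
which is regular in $x$ near $\spec X_1$.

Let $\mathring M^N\subset\mathring{\mc U}^N$ be the open sets where $X$ is invertible. We use the maps
\[
\sigma_c(X,U,I,J)=(cX,U,cI,J),\qquad \iota(X,U,I,J)=(X^{-1},U,-X^{-1}I,JX^{-1}).
\]
They replace $g$ by $g(x/c,u)$ and by $g(1/x,u)g(0,u)^{-1}$. Hence $\sigma$ is an action of $\C^*$ on $\mc U^N$ and $\iota$ is an involution of $\mathring{\mc U}^N$. Both commute with factorisation, and $\iota\sigma_c=\sigma_{1/c}\iota$. The element $\mu(0)$ is invariant under $\sigma$ and changes sign under $\iota$.

\section{Vector fields and connections}\label{sec:fields}

Let $\ep=(\ep_1,\ep_2)\in\C^2$. Let $P(x)$ be a scalar function and $A(x)$ a $\mf g$-valued function, both holomorphic near $\spec X$, and put $R(x)=(x-X)^{-1}$. We define the vector field $v=v(\ep_1,\ep_2,P,A)$ by
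\begin{equation}\label{field}
\begin{aligned}
\dot X&=\ep_1X+IeJ,\\
\dot U&=\ep_2U+P(X)-\oint\!\!\oint R(x)I\,\frac{A(x)-A(x')}{x-x'}\,JR(x'),\\
\dot I&=(\ep_1+\ep_2)I+UIe+\oint RIA,\qquad \dot J=-eJU-\oint AJR .
\end{aligned}
\end{equation}
It preserves the ADHM equation and descends to $\mf M_0$ and $\mf M$. If $A=s$ is constant, the three integrals are $0$, $Is$ and $sJ$. The field preserves direct sums, and it moves a point-like instanton along
\[
\xi=\ep_1x\,\de_x+(\ep_2u+P(x))\,\de_u .
\]
Hence a point of $\mc U^N$ is a zero of $v$ if and only if its bundle part is a zero of $v$ and its point-like instantons lie at zeros of $\xi$.

\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item At $E_1\sqcup E_2$, the component of $v(\ep_1,\ep_2,P,A)$ along $E_1$ is $v(\ep_1,\ep_2,P,A+[e,\mu_2])$.
\item The differential of $\iota$ at $E$ maps $v(\ep_1,\ep_2,tx,s)$ to $v(-\ep_1,\ep_2,t/x,r)$, where $r=s+[e,\mu_E(0)]$.
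\item The map $\sigma_c$ replaces $P(x),A(x)$ by $P(x/c),A(x/c)$. An element $\nu\in\mc N$ replaces $A$ by $\Ad(\nu)A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) To keep $X$ block diagonal, we subtract the infinitesimal action of an off-diagonal $\Psi\in\End K$. Its blocks are given by \eqref{offdiag} with $e$ inserted between $I$ and $J$. The additional terms in $\dot I_1$, $\dot J_1$ and $\dot U_{11}$ are
\[
U_{12}I_2e-\Psi_{12}I_2,\qquad J_2\Psi_{21}-eJ_2U_{21},\qquad U_{12}\Psi_{21}-\Psi_{12}U_{21}.
\]
By \eqref{offdiag} and the resolvent identity, these are the integral terms of \eqref{field} with $A=[e,\mu_2]$.

(2) Differentiate the formula for $\iota$, use $[X^{-1},U]=X^{-1}IJX^{-1}$, and subtract the action of the scalar $\ep_1\in\End K$. Part (3) is immediate.
\end{proof}

\begin{lemma}\label{lem:conn}
Let $A=s$ be constant. The derivation $\delta=v+\xi$ lifts to the cohomology of \eqref{monad}, with matrix
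\[
\mc A_x=s+ue+[e,\mu(x)]
\]
in the frame $t_x$. If $P=tx$, its matrix in the frame $t_u$ is $\mc A_u=s+ue+tJ(u-U)^{-2}I$. For $P=tx$ and for $P=t/x$, the field $v$ is tangent to $M^N$.
\end{lemma}
\begin{proof}
Put
\begin{equation}\label{bigM}
\mathbb M=\begin{pmatrix}-\ep_1&0&Ie\\ -\frac{P(x)-P(X)}{x-X}&-\ep_2&0\\ 0&-eJ&s+ue\end{pmatrix}.
\end{equation}
By \eqref{field}, the operators $\delta$, $\delta+\mathbb M$, $\delta-\ep_1-\ep_2$ on the three terms of \eqref{monad} commute with the differentials. Applying $\delta+\mathbb M$ to $t_x$ and $t_u$, and reducing modulo the first differential, gives $\mc A_x$ and $\mc A_u$. Thus, for $P=tx$,
\begin{equation}\label{gdot}
\dot g+\xi g+\mc A_xg=g\mc A_u .
\end{equation}
On $M^N$ both matrices are $\mf g$-valued, so $\dot g$ is tangent to $G$. The case $P=t/x$ follows from Lemma \ref{lem:rules}(2).
\end{proof}

At a zero of $v$ in $\mf M$, the vector \eqref{field} is the infinitesimal action of a unique $\Phi\in\End K$. Replacing $v$ by $\Phi$, acting on each copy of $K$, we obtain a connection $\nabla$ along $\xi$ on the complex and on the sheaf. At a zero $q=(x_0,u_0)$ of $\xi$, it acts linearly on the fibre of the complex. The \emph{spectrum at $q$} is the spectrum on the middle term minus the spectra on the outer terms. If the sheaf is locally free at $q$, this is the spectrum of $\nabla$ on its fibre.

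Put $\Lambda=\Q\ep_1+\Q\ep_2$. If $J=0$ or $P=0$, the matrix \eqref{bigM} is block triangular after reordering. Therefore
\begin{equation}\label{tri}
\text{spectrum at }q\ \equiv\ \spec(s+u_0e)\pmod\Lambda\qquad\text{if }J=0\text{ or }P=0 .
\end{equation}
Given $y\in\mf g$, choose $a\in\mf h$ with $\chi(a)=\chi(y)$. We say that a root $\alpha$ is \emph{resonant} for $y$ if $\alpha(a)\in\Lambda$.

\begin{lemma}\label{lem:line}
Let $s\in f+\mf b_+$ and let $E\in M^N$ be a zero of $v(\ep_1,\ep_2,tx,s)$. Then $E\in\mathring M^N$. If $\ep_1=0$, then $N=0$.
\end{lemma}
\begin{proof}
It suffices to show that $E$ is trivial on the line $x=c$ whenever $\ep_1c=0$. Such a line is tangent to $\xi$, so $\nabla$ restricts to it. Its matrix $\mc A_u$ belongs to
\[
\textstyle\sum_i\C^*f_i+\C^*ue+\mf b_++u^{-1}\mf g[[u^{-1}]].
\]
This set is preserved by Gauge transformations in the Iwahori subgroup of $G[[u^{-1}]]$. By the Birkhoff decomposition, after such a transformation the frame multiplied by $u^\kappa$ is regular on $\C_u$, for some coweight $\kappa$. Moreover $\kappa$ is in the coroot lattice, since nearby lines are not jumping.

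In the latter frame the matrix of $\nabla$ is polynomial in $u$. Its components along $f_i$ and $e$ have degrees exactly $\alpha_i(\kappa)$ and $1-\theta(\kappa)$. Hence $\kappa$ is dominant and $\theta(\kappa)\le1$. The only such element of the coroot lattice is $0$.
\end{proof}

\begin{lemma}\label{lem:coord}
Let $E=E_1\sqcup\dots\sqcup E_N$ with $E_j=(x_j,u_j,p_j)\in M^1$, and let $P=tx$ or $P=t/x$. Put $A_j(x)=s+\sum_{l\ne j}[e,p_l]/(x-x_l)$. Then $v(\ep_1,\ep_2,P,s)$ is given by
\begin{equation}\label{explicit}
\begin{aligned}
\dot x_j&=\ep_1x_j+(e|p_j),\\
\dot u_j&=\ep_2u_j+P(x_j)-(p_j|A_j'(x_j)),\\
\dot p_j&=(\ep_1+\ep_2)p_j-[A_j(x_j)+u_je,\,p_j].
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{birk}, the frame $t_xg_j$ is regular at $x=x_j$ for large $u$. Hence $g_j^{-1}(\delta g_j+\mc A_xg_j)$ is regular there. We compute it from \eqref{one} and the identity $[p_j,[p_j,y]]=-2(p_j|y)p_j$. With $\zeta=x-x_j$ and $C=A_j(x)+u_je$, the coefficients of $(u-u_j)^{-1}$ and $(u-u_j)^{-2}$ are
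\begin{gather*}
\frac{(\ep_1x_j+(e|p_j)-\dot x_j)p_j}{\zeta^2}+\frac{(\ep_1+\ep_2)p_j-[C,p_j]-\dot p_j}{\zeta},\\
-\frac{(p_j|C)p_j+\frac12[p_j,\dot p_j]}{\zeta^2}+\frac{(\ep_2u_j+P(x)-\dot u_j)p_j}{\zeta}.
\end{gather*}
The vanishing of their polar parts gives \eqref{explicit}.
\end{proof}

\section{Quantum KdV opers}\label{sec:opers}

For $r,s\in f+\mf b_+$ and $t\in\{0,1\}$ we put
\[
v^t_s=v(\ep_1,\ep_2,tx,s),\qquad W^t_r=v(-\ep_1,\ep_2,t/x,r),
\]
and we omit the superscript when $t=1$.

\begin{definition}
$\Op_N(r,\ep)$ is the zero scheme of $W_r$ on $\mathring M^N$.
\end{definition}

The field $W$ of the Introduction is $W_{f+a}$ with $\ep=(1,1-\hk)$. By Lemmas \ref{lem:rules}(2) and \ref{lem:line}, the map $\iota$ identifies $\Op_N(r,\ep)$ with the scheme of pairs $(E,s)\in M^N\times(f+\mf b_+)$ such that
\begin{equation}\label{pairs}
v_s(E)=0,\qquad s+[e,\mu_E(0)]=r .
\end{equation}
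Note that $r$ is the matrix of $\nabla$ on the fibre of $E$ at the origin.

Let $r=f+a$ and $\ep=(1,1-\hk)$, with $\hk\neq0,1$. The curves
\begin{equation}\label{leaf}
x=\hk z,\qquad u=z+\lambda z^{1-\hk}
\end{equation}
are integral curves of $\xi$, and $\xi=z\de_z$ on them. In the frame $t_x$, the restriction of $z^{-1}\nabla$ to \eqref{leaf} is
\[
\mc L_E=\de_z+\frac{f+a+[e,\mu(\hk z)-\mu(0)]}{z}+(1+\lambda z^{-\hk})e .
\]
By \eqref{ade} this is an oper. It differs from the ground state oper by a $\mf b_+$-valued term which is regular at $0$ and is $O(1/z)$ at $\infty$.

\begin{theorem}\label{thm:opers}
\begin{enumerate}
\item The singularities of $\mc L_E$ in $\C^*$ are regular and have trivial monodromy for all $\lambda$. Distinct points of $\Op_N$ give distinct opers.
\item The map $E\mapsto\mc L_E$ is a bijection from the points of $\Op_N$ at which $X$ has $N$ distinct eigenvalues to the quantum KdV opers of level $N$.
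\end{enumerate}
\end{theorem}
\begin{proof}
(1) The connection $\nabla$ is regular on $E$, and $\xi\ne0$ on \eqref{leaf}. Horizontal sections are therefore holomorphic, and their coordinates in the rational frame $t_x$ are meromorphic. This holds in every representation, since $E$ and its framing lift to the simply connected group.

Suppose that a rational $\mc N$-valued function $\nu(x)$ maps $\mc L_E$ to $\mc L_{E'}$. It fixes the term $ue$, so it relates two operators of the form $x\de_x+f+b(x)$ with $b(x)\in\mf b_+$. By induction on the principal degree, $\nu$ is regular wherever both functions $b$ are, in particular at $0$ and $\infty$.

Let $c\in\C^*$. Near the line $x=c$, and off it, $\nu$ defines a horizontal isomorphism $E\to E'$. This extends across the affine part of the line, which is transverse to $\xi$, and then across $(c,\infty)$ by Hartogs' theorem. Its restriction to $u=\infty$ is $\nu(x)$, so $\nu$ is regular at $c$. Thus $\nu$ is constant. It fixes $f+a$, hence $\nu=1$, and $E\cong E'$ as framed bundles.

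(2) If the eigenvalues are distinct, the residue of $\mc L_E$ at $w_j=x_j/\hk$ is $[e,p_j]/x_j$. The equation $\dot x_j=0$ reads $(e|p_j)=-x_j$. By \eqref{ade}, $\mc L_E$ has the form \eqref{oper}.

Conversely, let \eqref{oper} have trivial monodromy. Each residue $R_j=-\theta^\vee+\eta_j$ must then be semisimple, so $R_j=-\Ad(\nu_j)\theta^\vee$ with $\nu_j\in\mc N$ \cite[Sections 7, 8]{MR}. Put
\[
x_j=\hk w_j,\qquad p_j=-x_j\Ad(\nu_j)f_\theta,\qquad s=f+a+\textstyle\sum_jR_j .
\]
Then $\dot x_j=0$, the second equation in \eqref{pairs} holds, and $z\mc L=x\de_x+\mc A_x$ on \eqref{leaf}. It remains to choose $u_j$ so that $\dot u_j=0$ and $\dot p_j=0$.

Conjugating by $\nu_j^{-1}$, we may assume that $\nu_j=1$. Near $x_j$ the operator is $\de_x-\theta^\vee/(x-x_j)+B$, with $xB=A_j+ue+\theta^\vee$. Denote by $B^{(i)}$, $|i|\le2$, the components of $B$ in the gradation by $\theta^\vee$. The Gauge transformations $(x-x_j)^{\theta^\vee}$ and $\exp\big(B^{(2)}(x_j)/(x-x_j)\big)$ produce a simple pole with the nilpotent residue
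\[
\big(B^{(1)}+\de_xB^{(2)}+[B^{(0)},B^{(2)}]\big)(x_j).
\]
This residue must vanish, as in \cite[Section 8]{MR}. Write $A_j^{(2)}=\beta(x)e$ and $[A_j^{(0)}(x_j),e]=\gamma e$. We obtain $A_j^{(1)}(x_j)=0$ and
\[
x_j\beta'(x_j)+\ep_2u+x_j+(\gamma+1)(\beta(x_j)+u)=0 ,
\]
where $u$ is arbitrary because $\lambda$ is. Hence $\gamma=-1-\ep_2$. With $u_j=-\beta(x_j)$ this gives $\dot p_j=0$, and the last equation at $u=u_j$ is $\dot u_j=0$.
\end{proof}

\section{Compactness}\label{sec:compact}

Let $\mc Z\subset M^N\times S\times\C^2$ be the scheme of triples $(E,s,\ep)$ with $v_s(E)=0$, and let $\overline{\mc Z}$ be its closure in $\mf M\times S\times\C^2$. Define $\pi(E,s,\ep)=(\chi(r),\ep)$, with $r$ as in \eqref{pairs}. Bringing $s$ to $S$ by the action of $\mc N$ identifies $\Op_N(r,\ep)$ with a fibre of $\pi$.

\begin{lemma}\label{lem:nobubble}
Consider a point of $\overline{\mc Z}$ and a zero $q$ of $\xi$. If the class $0\in\C/\Lambda$ has multiplicity $n$ in the spectrum at $q$, then the sheaf is locally free at $q$.
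\end{lemma}
\begin{proof}
Choose an arc with parameter $\tau$, centred at the given point, whose generic point lies in $\mc Z$. Let $\mc R=\C[[x-x_0,u-u_0,\tau]]$ and let $\mc F$ be the cohomology of \eqref{monad} over $\mc R$. It has depth at least $2$. On the punctured spectrum $Y$ of $\mc R$ it is the adjoint bundle of a $G$-bundle. This holds by assumption where $\tau\ne0$, and the frames $t_x,t_u$ cover the rest of $Y$.

The derivation $\xi$ preserves the maximal ideal $\mf m$, and its eigenvalues on each $\mc R/\mf m^l$ lie in $\Lambda$. Grouping the generalised eigenspaces of $\nabla$ modulo $\mf m^l$ by their classes in $\C/\Lambda$, and passing to the limit, we obtain a finite $\mc R$-linear gradation of the complex. It induces a gradation $\mc F=\bigoplus_\gamma\mc F_\gamma$ compatible with the bracket. By hypothesis $\mc F_0$ has rank $n$.

Choose an additive map $\ell:\C/\Lambda\to\Q$ which is non-zero on the non-zero classes that occur. Multiplication by $\ell(\gamma)$ on $\mc F_\gamma$ is a derivation, hence a section of $\mc F|_Y$. This section is regular semisimple with constant eigenvalues, so it reduces the structure group to $T$. Since $\mc R$ is factorial, $\operatorname{Pic}Y=0$ and $\mc F|_Y$ is trivial. By the depth condition, $\mc F$ is free.
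\end{proof}

For $c\in\C^*$ put $\gamma_c=c^{\rho^\vee}$, and consider the action
\begin{equation}\label{homog}
(X,U,I,J;s,\ep)\mapsto\big(c^{h+1}X,\,c^hU,\,c^{2h+1}I\gamma_c^{-1},\,\gamma_cJ;\ c\Ad(\gamma_c)s,\,c\ep\big).
\end{equation}
It maps $v_s$ to $c^{-1}$ times the field with the new parameters, and $r$ to $c\Ad(\gamma_c)r$. All generators of the ring of $\mc U^N\times S\times\C^2$ have positive weight.

\begin{proposition}\label{prop:compact}
\begin{enumerate}
\item A sequence in $\mc Z$ on which $\pi$ is bounded has a subsequence converging in $\overline{\mc Z}$. In particular, $\Op_N(r,\ep)$ is finite for all $(r,\ep)$.
\item If $\pi$ tends to $(\chi(r),\ep)$ and $r$ has no resonant root, the limit has no point-like instanton at the origin.
\item There is a finite union $\Sigma\subset\mf h\times\C^2$ of hyperplanes, of the forms $\ep_i=0$ and $\alpha(a)=m\ep_1+m'\ep_2$ with $\alpha$ a root and $m,m'\in\Q$, such that the family $\Op_N(f+a,\ep)$ is finite over the complement of $\Sigma$.
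\end{enumerate}
\end{proposition}
\begin{proof}
(1) The functions $T_j=\tr r^j$, $1\le j\le\dim\mf g$, extend to $\overline{\mc Z}$ as the power sums of the spectrum at the origin. We claim that the map $((T_j),\ep)$ is proper. It is homogeneous for \eqref{homog}, so it suffices to show that its zero fibre lies over the vertex, with $s=f$.

At a point of this fibre the bundle part is trivial by Lemma \ref{lem:line}. Hence all $J\varpi I$ vanish, and $J=0$. Since $\Lambda=0$, formula \eqref{tri} shows that $s$ is nilpotent, that is $s=f$. The point-like instantons lie at zeros $(0,u_0)$ of $\xi=x\de_u$. If $u_0\ne0$ then $f+u_0e$ is regular semisimple, which is excluded by \eqref{tri} and Lemma \ref{lem:nobubble}. This proves the claim. A fibre of $\pi$ is then a relatively compact subvariety of an affine variety, hence finite.

(2) This is Lemma \ref{lem:nobubble} at the origin.

(3) The image of $\overline{\mc Z}\setminus\mc Z$ under the above proper map defines a closed algebraic subset of $\mf h\times\C^2$. If $\ep_1\ep_2\ne0$, the origin is the only zero of $\xi$. By Lemma \ref{lem:nobubble}, the subset lies in the countable union of the stated hyperplanes, hence in finitely many of them.
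\end{proof}

\begin{definition}
$F_N(r,\ep)$ is the sum of the residues of $W_r$ at the points of $\Op_N(r,\ep)$. We put $F_0=1$.
\end{definition}

By Lemma \ref{lem:rules}(3), $F_N$ depends on $r$ only through $\chi(r)$. We also write $F_N(a,\ep)$ for $F_N(f+a,\ep)$. It is the trace of a finite family of complete intersections, so it is a rational function, regular off $\Sigma$. By \eqref{homog} it is homogeneous of degree $-d$.

\section{The duality of affine opers}\label{sec:duality}

\begin{theorem}\label{thm:duality}
There is a canonical isomorphism $\Op_N(r,\ep_1,\ep_2)\cong\Op_N(r,\ep_2,\ep_1)$. Combined with \eqref{homog}, it identifies the opers with parameters $(a,\hk)$ and $(\check a,\check k)$. For $\lambda\neq0$, after the substitution
\begin{equation}\label{subst}
\check z=(1-\hk)^{-h}\lambda z^{1-\hk},\qquad \check\lambda\check z^{1-\check k}=(1-\hk)^{-h}z,
\end{equation}
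corresponding operators are related by a $G$-valued Gauge transformation which is rational in $z$ and $\check z$.
\end{theorem}
\begin{proof}
Put $x^\vee=x+(\ep_2-\ep_1)u$ and $X^\vee=X+(\ep_2-\ep_1)U$. This linear change of coordinates preserves $M^N$. For the field $v_s$, formula \eqref{field} gives
\[
\dot X^\vee=\ep_2X^\vee+IeJ,\qquad \dot U=\ep_1U+X^\vee ,
\]
while $\dot I$ and $\dot J$ are symmetric in $\ep_1,\ep_2$. Thus the change of coordinates exchanges $\ep_1$ and $\ep_2$ in $v_s$, and likewise in $\xi$.

The frame $t_u$ and the matrix $\mc A_u$ do not change, so $\nabla$ is the same in both descriptions. The elements $r$ and $r^\vee$ are the matrices of $\nabla$ at the origin in the two $G$-frames $t_x$ and $t_{x^\vee}$. Hence $\chi(r)=\chi(r^\vee)$ on the scheme $\mc Z$, and the fibres of $\pi$ are identified.

The two operators are the restriction of $\nabla$ to one curve \eqref{leaf}, written in these two frames. On this curve $x^\vee=-\hk\lambda z^{1-\hk}$. Applying \eqref{homog} with $c=1/(1-\hk)$ gives $(\check a,\check k)$ and \eqref{subst}.
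\end{proof}

\begin{corollary}\label{cor:sym}
$F_N(a,\ep_1,\ep_2)=F_N(a,\ep_2,\ep_1)$.
\end{corollary}
\begin{proof}
Let $m$ denote local coordinates on $M^N$. For fixed $E$ the map $s\mapsto r$ is a translation. Hence $F_N(r_0,\ep)$ is the total Grothendieck residue of $dm\wedge ds$ on $\mathring M^N\times(f+\mf b_+)$ with respect to the equations $(v_s,\,r-r_0)$.

Write $(E,s)=\nu\cdot(E',s')$ with $s'\in S$, and $r=\Ad(\nu')\chi(r)$, where $\nu,\nu'\in\mc N$. Kostant's isomorphism has constant Jacobian, and for fixed $(E',s')$ the map $\nu\mapsto\nu'$ is a right translation. Taking the residue in $\nu$, we find that $F_N$ is the total residue of $dm\wedge ds'$ on $\mathring M^N\times S$ with respect to $(v_{s'},\,\chi(r)-\chi(r_0))$. This depends only on the restriction of $\chi(r)$ to the scheme $\mc Z$, which is the same in the two descriptions.
\end{proof}

\section{Resonances}\label{sec:res}

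We now compare the poles of the two functions
\[
F^1_N=F_N(a,\ep),\qquad F^0_N=Z_N(a,-\ep_1,\ep_2),
\]
both regarded as functions of $r\in f+\mf b_+$ through $\chi(r)=\chi(a)$.

We call $(r,\ep)$ \emph{simple} if $\ep_1,\ep_2$ are linearly independent over $\Q$ and $r$ has at most one pair $\pm\alpha$ of resonant roots. In that case we say that $r$ has \emph{type $\pm$} if some root takes the value $\pm m\ep_1+m'\ep_2$, with $m,m'$ positive integers. The two types exclude each other.

\begin{lemma}\label{lem:bubble}
Let $E\in M^l$, $l>0$, be a zero of $v^0_s$, and let $r=s+[e,\mu_E(0)]$. If one of $(s,\ep)$, $(r,\ep)$ is simple, then so is the other, $s$ has type $+$, and $r$ has type $-$. Moreover, the zeros of $v_s^0$ in $\bigsqcup_{l>0}M^l$ form a single $\sigma$-orbit, and the linearisation of $v_s^0$ is invertible on its normal space.
\end{lemma}
\begin{proof}
By \eqref{tri}, $r$ and $s$ have the same number of resonant roots. Since $v^0_s(\tr U^j)=j\ep_2\tr U^j$, the matrix $U$ is nilpotent. Hence $g=1+\gamma(u)x^{-m}+O(x^{-m-1})$, with $m\ge1$ and $0\ne\gamma\in u^{-1}\mf g[u^{-1}]$. Let $\gamma_0u^{-m'}$ be the most singular term of $\gamma$. Equation \eqref{gdot} gives $[s,\gamma_0]=(m\ep_1+m'\ep_2)\gamma_0$. So $s$ has type $+$. It is conjugate to an element $b\in\mf h$ with $\alpha(b)=m\ep_1+m'\ep_2$, and no root takes a value in $\mathbb Z\ep_2$ on $b$.

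By the Frobenius method, an entire function $\phi:\C\to G$ transforms $\ep_2u\de_u+s+ue$ into $\ep_2u\de_u+b$. Now an instanton is the same as a holomorphic $G$-bundle on $\PP^1_x\times\C_u$, framed along $x=\infty$, which is trivial on all but finitely many lines $u=\mathrm{const}$. Changing the framing by $\phi$ is therefore a biholomorphism of each $M^l$, and it commutes with $\sigma$.

The field $v_s^0$ is characterised by the existence of a lift of $v^0_s+\xi$ whose matrix along $x=\infty$ is $s+ue$. So the biholomorphism maps it to the generator of a torus action, whose zeros satisfy $\xi g+[b,g]=0$. Expanding $\log g$ in powers of $x^{-1}$ and $u^{-1}$, we find that the non-trivial zeros are
\[
g=\exp(c\,e_\alpha x^{-m}u^{-m'}),\qquad c\in\C^* .
\]
They form one $\sigma$-orbit. It is non-degenerate, being the zero set of a generator of a torus action on a smooth variety.

Finally, in the copy of $SL_2$ attached to $\alpha$, the frame
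\[
t_x\begin{pmatrix}cx^{-m}&0\\ u^{m'}&x^m/c\end{pmatrix}=t_u\begin{pmatrix}0&-u^{-m'}\\ u^{m'}&x^m/c\end{pmatrix}
\]
is regular on $\C^2$. In this frame the connection has matrix $b-m\ep_1\alpha^\vee$, which is thus conjugate to $r$. The value of $\alpha$ on it is $-m\ep_1+m'\ep_2$.
\end{proof}

Replacing $\ep_1$ by $-\ep_1$, we can apply the lemma to $W^0_r$, with the two types exchanged. For very general parameters it shows that the vertex is the only zero of $W^0_r$ on $\mc U^N$. The scaling $(U,I)\mapsto(cU,cI)$ replaces $e$ by $e/c$ in $W^0_r$, and the limit $c\to\infty$ generates a torus action. By (R1) and (R3) of the Appendix,
\begin{equation}\label{F0}
F^0_N(r,\ep)=\Res_{\mathrm{vertex}}W^0_r .
\end{equation}

\begin{lemma}\label{lem:escape}
Let $(r_i,\ep^{i})$ converge to a simple point $(r,\ep)$, and let $E_i'\in\Op_N(r_i,\ep^{i})$. After passing to a subsequence, either $E_i'$ converges in $\mathring M^N$, or
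\[
E_i'=\sigma_{c_i}(D_i')\sqcup C_i',\qquad c_i\to\infty .
\]
In the second case $D_i'$ converges to a zero $D'\in\mathring M^l$ of $W^0_r$, with $l>0$, and $C_i'$ converges to a point of $\Op_{N-l}(r+[e,\mu_{D'}(0)],\ep)$.
\end{lemma}
\begin{proof}
Let $(E_i,s_i,\ep^{i})\in\mc Z$ be obtained from $\iota E_i'$ by the action of $\nu_i\in\mc N$. By Proposition \ref{prop:compact} we may assume that $s_i$ converges, and that $E_i$ converges in $\mc U^N$ to a bundle $C$ together with point-like instantons at the origin. By Lemma \ref{lem:line} we can factorise $E_i=C_i\sqcup D_i$, where $C_i\to C$ and $D_i$ tends to the vertex. By Lemma \ref{lem:rules}(1), $D_i$ is a zero of the field with $P=x$ and $A_i=s_i+[e,\mu_{C_i}]$. The functions $A_i$ converge near $x=0$. Put $s^{(0)}=\lim A_i(0)$.

Suppose that $D_i$ has positive charge. The generators of the coordinate ring have positive $\sigma$-weight, except for the $\tr U^j$, which are invariant. So we can choose $c_i\to\infty$ such that a subsequence of $\sigma_{c_i}D_i$ converges to a point other than the vertex. By Lemma \ref{lem:rules}(3), the limit is a zero of $v^0_{s^{(0)}}$. It consists of a non-trivial bundle $D^{(1)}$ and of point-like instantons at the origin. Put $s^{(1)}=s^{(0)}+[e,\mu_{D^{(1)}}(0)]$, and repeat the argument with the factor that still tends to the vertex.

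The process stops after $p\le N$ steps. Since $\mu(0)$ is additive and $\sigma$-invariant, $\Ad(\nu_i)r_i$ converges to $s^{(p)}$. By Kostant's isomorphism $\nu_i$ converges, so we may undo the normalisation and assume that $s^{(p)}=r$. By Lemma \ref{lem:bubble} all the $s^{(j)}$ are simple, those with $j<p$ have type $+$, and those with $j>0$ have type $-$. Hence $p\le1$. Applying $\iota$ gives the statement.
\end{proof}

\begin{proposition}\label{prop:wall}
Suppose that $F^1_m=F^0_m$ for all $m<N$. Then $F^1_N-F^0_N$ is holomorphic at every simple point $(r_*,\ep_*)$.
\end{proposition}
\begin{proof}
If $W^0_{r_*}$ has no zero in $M^l$ for $0<l\le N$, both functions are holomorphic, by (R1), formula \eqref{F0} and Lemma \ref{lem:escape}.

Otherwise these zeros form one $\sigma$-orbit $O\subset\mathring M^l$, with finite stabiliser $\Gamma$. The element $s_*=r_*+[e,\mu_O(0)]$ has type $+$, so the previous case applies to $(s_*,\ep_*)$. Choose a small $\Gamma$-invariant slice $\mc S$ to $O$. Let $\mc B^0$ be a relatively compact neighbourhood of the vertex in $\mc U^{N-l}$, and $\mc B^1$ one of $\Op_{N-l}(s_*,\ep_*)$ in $\mathring M^{N-l}$. For a small disc $\Delta$ around $0$, consider the map
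\[
(\Delta\setminus0)\times\mc S\times\mc B^t\ni(\zeta,D,C)\longmapsto\sigma_{1/\zeta}(D)\sqcup C .
\]
Modulo $\Gamma$ it is an open embedding, into $\mc U^N$ for $t=0$ and into $\mathring M^N$ for $t=1$. Gluing $(\Delta\times\mc S\times\mc B^t)/\Gamma$ along it, we obtain a complex space $\mc X^t$ with a new divisor $\zeta=0$.

By Lemma \ref{lem:rules}, the components of $W^t_r$ along the rescaled first factor and along $C$ are
\[
v\big(-\ep_1,\ep_2,\ t\zeta/x,\ r+[e,\mu_C(x/\zeta)]\big),\qquad v\big(-\ep_1,\ep_2,\ t/x,\ r+[e,\mu_D(\zeta x)]\big).
\]
Both are holomorphic at $\zeta=0$, and $\mu_C(x/\zeta)=O(\zeta)$. We split the first one into its parts along the $\sigma$-orbits and along $\mc S$. We see that $W^t_r$ extends to $\mc X^t$, in the form
\[
\dot\zeta=\zeta\big(\kappa(D)+O(\zeta)\big),\qquad \dot D=\overline W(D)+O(\zeta),\qquad \dot C=W^t_{r+[e,\mu_D(0)]}+O(\zeta).
\]
The function $\kappa$ and the field $\overline W$ are determined by $W_r^0$ on $M^l$, so they do not depend on $t$.

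By Lemma \ref{lem:bubble}, for $(r,\ep)$ near $(r_*,\ep_*)$ the field $\overline W$ has a unique zero $D_0\in\mc S$, which is non-degenerate. For very general parameters $\kappa(D_0)\ne0$, because $W^0_r$ then has no zero in $M^l$. In that case we can compute the residue of the zeros lying on $\zeta=0$. Take coordinates $y$ on $\mc S$ centred at $D_0$, and rescale $(\zeta,y)\mapsto(\tau^2\zeta,\tau y)$. As $\tau\to0$, the field tends to the product of a non-degenerate linear field in $(\zeta,y)$ and of $W^t_{s}$, where $s=r+[e,\mu_{D_0}(0)]$. By (R1), (R2) and (R4), the residue is
\[
\frac{F^t_{N-l}(s,\ep)}{|\Gamma|\,\kappa(D_0)\det d\overline W(D_0)} .
\]
By hypothesis this quantity is the same for $t=0$ and $t=1$. We denote it by $H$.

At $(r_*,\ep_*)$ the zero set on $\mc X^t$ is compact. For $t=0$ it is a curve joining the vertex to a point of $\zeta=0$, and for $t=1$ it is finite. For nearby very general parameters, all the zeros lie close to this set; for $t=1$ this is Lemma \ref{lem:escape}. By (R1), the total residue $F^t_N+H$ is holomorphic at $(r_*,\ep_*)$. Subtracting the two cases proves the proposition.
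\end{proof}

\section{The localisation formula}\label{sec:formula}

It remains to bound the poles along $\ep_1\ep_2=0$.

\begin{lemma}\label{lem:order}
The function $F_N$ has a pole of order at most $N$ along $\ep_1=0$.
\end{lemma}
\begin{proof}
Fix $\ep_2\ne0$ and a very general $a$, put $r=f+a$, and let $\ep_1\to0$. By Proposition \ref{prop:compact} and Lemma \ref{lem:line}, any limit of the corresponding points of $\mc Z$ consists of point-like instantons on the line $\ep_2u+x=0$, none of them at the origin. So $X$ remains invertible in the limit, $\mu(0)$ tends to $0$, and the normalising elements of $\mc N$ converge. Therefore $\Op_N(r,\ep)$ stays in a compact subset of $\mathring{\mc U}^N$.

Put $c=1/(\ep_1-\ep_2)$ and apply the automorphism $U\mapsto U-cX^{-1}$ of $\mathring{\mc U}^N$, which is conjugate by $\iota$ to a linear change of coordinates. By \eqref{field}, $W_r$ becomes
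\[
W=v(-\ep_1,\ep_2,0,A),\qquad A(x)=r+ce/x .
\]
Let $\mc J$ be the ideal generated by the image of $W$, in the ring of $\mathring{\mc U}^N$ with $\ep_1$ and $c$ adjoined. By Lemma \ref{lem:line}, its zero set at $\ep_1=0$ is the space $\Sym^N\C^*$ of point-like instantons on the line $u=0$.

\emph{Claim.} There is a finite set $\Xi\subset\C^*$ such that $\ep_1\in\mc J$ locally at every configuration containing a point $x_1\notin\Xi$.

Factorise off the $m$ points that lie at $x_1$. Grade $\C[\mc U^m]$ by $\deg U=\deg I=1$ and $\deg X=\deg J=0$, and let $\mc I$ be the ideal of elements of positive degree. By Lemma \ref{lem:rules}(1) and \eqref{field}, $W$ does not lower this degree, so it preserves the ideal generated by $\mc I$. It therefore acts on the finite-dimensional space $\mc I/\mf m\mc I$, where $\mf m$ is the maximal ideal of our point in $\mc U^m$. Since $\mu=0$ on the other factor, it acts as $v(0,\ep_2,0,A)$.

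This action is the sum of $\ep_2\deg$, of the action of $A(x_1)\in\mf g$, and of terms that raise the weight under the dilations centred at $(x_1,0)$. By translation, the graded $\mf g$-module $\mc I/\mf m\mc I$ does not depend on $x_1$. So the determinant of the action is a polynomial in $a$ and $1/x_1$. It does not vanish at $a=0$, $1/x_1=0$, where $A=f$ is nilpotent. For our choice of $a$ it has finitely many zeros $x_1$, and we let $\Xi$ be their union over $m\le N$.

For $x_1\notin\Xi$, Nakayama's lemma gives $\mc I\subset\mc J$ locally. Now
\[
W(\tr X_1)=-\ep_1\tr X_1+\tr(eJ_1I_1),
\]
where $\tr X_1$ is a unit and the last term lies in $\mc I$. This proves the claim in the analytic local ring, and hence in the algebraic one by faithful flatness.

By the claim, the ideal $(\mc J:\ep_1)$ has finitely many zeros on the $N$-dimensional variety $\Sym^N\C^*$. The same is then true of $N$ suitable elements $\phi_1,\dots,\phi_N$ of this ideal. Write $\ep_1\phi_j=\beta_j(W)$, where the $\beta_j$ are holomorphic $1$-forms, regular at $\ep_1=0$. Let $y_i$ be generators of the ring of $\mathring{\mc U}^N$, and put
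\[
\omega=\frac1{\ep_1}\sum_{j=1}^N\overline{\phi_j}\,\beta_j+\sum_i\overline{Wy_i}\,dy_i,\qquad\text{so that}\qquad\omega(W)=\sum_j|\phi_j|^2+\sum_i|Wy_i|^2 .
\]
At $\ep_1=0$ the function $\omega(W)$ has finitely many zeros. Choose a cut-off function $\psi$ equal to $1$ near these zeros and near the compact set found at the beginning. For $\ep_1\ne0$ the field $\xi$ has no zero with $x\neq0$, so all the zeros of $W$ lie in $\mathring M^N$. Hence $F_N$ is given by \eqref{resint}.

On the support of $d\psi$, the function $\omega(W)$ is bounded below as $\ep_1\to0$. Each $\beta_j$ occurs at most once in each term of $\omega\wedge(\bar\de\omega)^{d-1}$. Therefore $F_N=O(\ep_1^{-N})$.
\end{proof}

\begin{theorem}\label{thm:main}
For every simple Lie algebra $\mf g$, every $N\geq 0$, and $(a,\ep_1,\ep_2)\notin\Sigma$,
\[
Z_N(a,-\ep_1,\ep_2)=\sum_{E\in\Op_N(f+a,\ep)}\Res_EW_{f+a}.
\]
\end{theorem}
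\begin{proof}
The fixed locus of $T$ in $\mc U^N$ is $\Sym^N\C^2$. By the localisation theorem, the equivariant fundamental class of $\mc U^N$ is a multiple of that of $\Sym^N\C^2$. The denominator of the coefficient is a product of characters that are non-trivial on $T$. The volume of $\Sym^N\C^2$ is $1/(N!(\ep_1\ep_2)^N)$. Hence $(\ep_1\ep_2)^NF^0_N$ has no pole along any hyperplane $m\ep_1+m'\ep_2=0$.

The same holds for $(\ep_1\ep_2)^NF^1_N$, by Proposition \ref{prop:compact}(3), Lemma \ref{lem:order} and Corollary \ref{cor:sym}.

We argue by induction on $N$, the case $N=0$ being trivial. Every other irreducible hypersurface of $\mf h\times\C^2$ contains a simple point. By Proposition \ref{prop:wall}, the rational function $(\ep_1\ep_2)^N(F^1_N-F^0_N)$ has no poles, so it is a polynomial. It is homogeneous of degree $2N-2h^\vee N<0$, and therefore it vanishes.
\end{proof}

Formula \eqref{main} is the case $\ep=(1,1-\hk)$. At an oper with distinct singularities, $\Jac$ is the Jacobian determinant of \eqref{explicit} on $(\C^2\times\mc O_{\min})^N$, with $(\ep_1,\ep_2,P,s)$ replaced by $(-1,1-\hk,1/x,f+a)$. In these coordinates the singularities are $w_j=1/(\hk x_j)$.

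\section{The $\mf{sl}_2$ case}\label{sec:sl2}

Let $a=\operatorname{diag}(b,-b)$ and $\kappa=1-\hk$. In \eqref{explicit}, the equations $\dot x_j=0$ and $\dot p_j=0$ determine $p_j$ and $u_j$. We write the remaining equations $\dot u_j=0$ in the variables $w_j$, with $y_{jl}=w_j/(w_j-w_l)$. They read $B_j=0$, where
\[
B_j=\hk w_j+\kappa\Big(\frac{\hk^2}{4}-b^2\Big)-\sum_{l\ne j}\Big(4y_{jl}^3-3(1+\hk)y_{jl}^2+\hk(1+\hk)y_{jl}\Big).
\]
This is the system for the monster potentials of \cite{BLZ}, in the form of \cite[Section 11]{MR}. The elimination is triangular and gives
\[
\Jac=2^N\det\big(w_l\,\de B_j/\de w_l\big).
\]
For $N=1$ we find $1/\Jac=2/\big(\kappa(4b^2-\hk^2)\big)$. For $N=2$, the quantity $y=(y_{12}-\frac12)^2$ is a root of
\[
Q(y)=8y^2+(2\kappa^2-3\kappa-2)y+\kappa\big(\tfrac14(\kappa-2)^2-b^2\big),
\]
and $\Jac=4y(4y-1)(4y+\kappa^2-1)Q'(y)$. Summing over the two roots, we obtain
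\[
\sum\frac1{\Jac}=\frac{8(\kappa-1)^2-\kappa-8b^2}{\kappa^2\big((\kappa-1)^2-4b^2\big)\big((\kappa-2)^2-4b^2\big)\big((2\kappa-1)^2-4b^2\big)} .
\]
Both results agree with Nekrasov's sums over pairs of Young diagrams \cite{Ne} at $(\ep_1,\ep_2)=(-1,\kappa)$.

\section*{Appendix. Residues of vector fields}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We recall the construction of Bott \cite{Bo}, in a form that allows singularities. Let $v$ be a holomorphic vector field on a reduced complex space of pure even dimension $d$, and let $C$ be a compact open subset of its zero set. Smooth forms are, locally, restrictions of smooth forms on an ambient space, and Stokes' theorem holds for them. The operator $\mc D=\bar\de+i_v$ has square zero.

Let $\Theta$ be a compactly supported, $\mc D$-closed, even form which equals $1$ near $C$ and whose support contains no other zero of $v$. We define
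\[
\Res_Cv=(2\pi i)^{-d}\int\Theta .
\]
If $\omega$ is a $(1,0)$-form with $\omega(v)\ne0$, then $\mc D\omega$ is invertible and $\mc D(\omega/\mc D\omega)=1$. The difference of two choices of $\Theta$ is supported where $v\neq0$. It is therefore $\mc D$-exact, and the residue is well defined.

One choice is $\Theta=\psi+\bar\de\psi\wedge\omega/\mc D\omega$, where $\psi$ is a cut-off function and $\omega(v)\ne0$ on the support of $d\psi$. It gives
\begin{equation}\label{resint}
\Res_Cv=-(2\pi i)^{-d}\int\bar\de\psi\wedge\frac{\omega\wedge(\bar\de\omega)^{d-1}}{\omega(v)^d}.
\end{equation}
The residue is additive in $C$ and has the following properties.
\begin{enumerate}[(R1)]
\item If $v$ depends holomorphically on parameters, so does the total residue of the zeros near $C$. Indeed, $\psi$ and $\omega$ can be kept fixed in \eqref{resint}.
\item At an isolated zero in the smooth locus, it is the Grothendieck residue of $dz_1\cdots dz_d/(v_1\cdots v_d)$, by the Bochner--Martinelli formula. At a non-degenerate zero it equals $1/\det dv$.
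\item If $v$ is a generic generator of a torus action with a single fixed point, it is the equivariant multiplicity at that point. This follows by pulling $\Theta$ back to an equivariant resolution and applying the formula of \cite{Bo} to the fixed components.
\item It is multiplicative for products, and it is divided by $|\Gamma|$ on passing to the quotient by a finite group $\Gamma$ acting generically freely. Indeed, the forms $\Theta$ can be multiplied and pulled back.
\end{enumerate}

\end{document}
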